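# Exact Euclidean bipartite matching in truly subquadratic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute a minimum-cost perfect matching between $N$ red and $N$ blue points in the plane, with arbitrary real coordinates, in expected time $N^{7/4+o(1)}$. The best previous bound was $N^2\,\mathrm{polylog}\,N$. We also compute a $(1+\varepsilon)$-approximation in time $N^{1+o(1)}\log(2/\varepsilon)$. The same method solves the assignment problem with $m$ edges and arbitrary real costs in time $mN^{3/4+o(1)}$, a polynomial improvement on the Hungarian method.

## 1. Introduction

### Previous results

**Exact matching.** Vaidya [Vai89] solved Euclidean bipartite matching in the plane in $O(N^{5/2}\log N)$ time. Agarwal, Efrat and Sharir [AES99] improved this to $O(N^{2+\delta})$, and Kaplan et al. [KMRSS20] to $N^2\,\mathrm{polylog}\,N$. Subquadratic bounds were known only for restricted inputs:

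- $O(N^{3/2+\delta}\log(N\Delta))$ for integer coordinates bounded by $\Delta$ [Sha13];
- $\tilde O(N^{7/4}\log\Delta)$ in expectation for two samples from one distribution, where $\Delta$ is the spread [GRS23].

Breaking the quadratic bound for arbitrary real coordinates is a long-standing open problem, even for the $\ell_1$ norm. See [RSS25, PO26] for recent accounts.

**High accuracy.** With logarithmic dependence on $1/\varepsilon$, the best bounds were about $N^{3/2}$ [SA12]. Faster algorithms depend polynomially on $1/\varepsilon$; see for example [RA20, LR21]. Lahn and Raghvendra [LR21] call breaking the $N^{3/2}$ barrier a major open question, and note that no exact algorithm does so.

**General graphs.** For real costs, the best bound we know of is $O(N(m+N\log N))$ [FT87]. Polynomially bounded integer costs can be handled in $m^{1+o(1)}$ time [C+22, B+23]. For the special case of shortest paths with real weights, the $mN$ bound was first broken by Fineman [Fin24].

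### New results

Call a cost *geometric* if it is $\|a-b\|_2$ or $\|a-b\|_2^2$ in the plane, or $\|a-b\|_1$ in a fixed dimension.

**Theorem 1.** For a geometric cost and arbitrary real coordinates, a minimum-cost perfect matching between $N$ red and $N$ blue points can be computed in expected time $N^{7/4+o(1)}$.

**Theorem 2.** For the same inputs and $0<\varepsilon\le1$, a $(1+\varepsilon)$-approximate perfect matching can be computed in expected time $N^{1+o(1)}\log(2/\varepsilon)$. For squared Euclidean cost and points in $\{0,\dots,\Delta\}^2$, an exact optimum takes expected time $N^{1+o(1)}\log(2\Delta)$.

**Theorem 3.** Suppose a bipartite graph has $N$ vertices per side, $m$ edges, real costs and a perfect matching. A minimum-cost perfect matching can be computed in expected time $mN^{3/4+o(1)}$.

All algorithms are Las Vegas. We use the usual real RAM of computational geometry, with random bits and $O(\log N)$-bit integer words. We never take the floor of a real number.

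### Method

Our scaling step (Section 4) recomputes prices as distances, as in the planar min-cost flow algorithm of Karczmarz and Sankowski [KS19]. During a cost scale, they do not adjust the dual prices. The prices only define a rounded graph of reduced costs, and new prices are computed from scratch afterwards. This lets them work in a compressed graph. In particular, they use the fact that the zeros of a nonnegative Monge matrix of reduced costs have a near-linear description.

Our method has two main ingredients.

First, we show that nonnegative geometric reduced costs have an almost-linear description at *every* threshold, up to a constant factor (Section 3). One scale then takes almost-linear time (Section 4).

Second, since prices need not be inherited, we can skip scales. We guess new prices along a random tree (Section 6) and repair the few wrong guesses (Section 5). A walk-counting potential shows that about $N^{3/4}$ such jumps suffice (Section 8).

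We also borrow flows on biclique covers [CCCK24], Clarkson's sampling recursion [Cla88], boosting of approximate dual solutions [Zuz23], elimination of high-slack edges [Tar85], ball growing [Awe85], and deletion and reinsertion of separator vertices [LT80].

## 2. Preliminaries

An *instance* is a bipartite graph with sides $A$ (red) and $B$ (blue) and real costs $c$ that has a perfect matching. Its *size* is $n=|A|=|B|$, and $V=A\cup B$. Every instance below is an induced subgraph of the input, so $n\le N$. We assume that $N$ exceeds a large constant.

A *potential* is a vector $y\in\mathbb R^V$. The *slack* of an edge is $s_y(ab)=c(ab)-y(a)-y(b)$, and $y$ is *feasible* if all slacks are nonnegative. Functions extend to sets by summation. Every perfect matching $M$ satisfies
$$s_y(M)=c(M)-y(V). \tag{1}$$

A *solution* is a pair $(M,y)$ with $M$ perfect and $y$ feasible. Its *gap* is $s_y(M)$. We have $y(V)\le \mathrm{OPT}\le c(M)$. A solution of gap $0$ exists by LP duality, and we call it and its potential *optimal*. Adding a constant to $y$ on $A$ and subtracting it on $B$ changes no slack.

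### Compact graphs and two oracles

We write $O^*(x)$ for $x\tau N^{o(1)}$. Here $\tau=1$ for geometric costs, and $\tau$ is the maximum degree for explicit graphs. All running times are expected.

A graph is *compact* if it is given as an edge-disjoint union of bicliques $A_i\times B_i$ of total size $\sum_i(|A_i|+|B_i|)=O^*(N)$. Its *hub network* has one extra node for each biclique, with arcs from $A_i$ and arcs to $B_i$. Matchings in the graph correspond to integral flows in this network.

We use two results for digraphs with $m$ arcs and polynomially bounded integer data. A min-cost flow can be computed in $m^{1+o(1)}$ time [C+22, B+23]. If there is no negative cycle, single-source distances can be computed in near-linear expected time [BNW22].

The main algorithm needs two oracles.

**(C) Closest pair.** Maintain sets $A'\subseteq A$ and $B'\subseteq B$ with real weights $w$, under insertions and deletions. Report an edge between them minimizing $c(ab)-w(a)-w(b)$, if there is one. Each operation takes $O^*(1)$ amortized time.

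**(T) Thresholds.** Given a feasible $y$, fix in $O^*(N)$ time a function $\tilde s$ with
$$\tilde s\le s_y\le\alpha\tilde s,$$
where $\alpha$ is a constant positive integer. Afterwards, in $O^*(N)$ time, evaluate $\tilde s$ on an edge, or output either graph $\{\tilde s\le\theta\}$ or $\{\tilde s<\theta\}$ in compact form for a given $\theta$.

**Theorem 4.** Given (C) and (T), an optimal solution can be computed in time $O^*(N^{7/4})$.

For geometric costs, (C) is known. Dynamic additively weighted nearest neighbors take polylogarithmic amortized expected time for $\ell_2$ [KMRSS20], squared $\ell_2$ [Cha10] and $\ell_1$ [Vai89]. Closest pairs reduce to nearest neighbors with polylogarithmic overhead [Epp95]. As usual, degeneracies inside these structures are resolved by symbolic perturbation. Section 3 proves (T), so Theorem 4 implies Theorem 1.

Theorem 4 also implies Theorem 3. Let $D=\lceil m/N\rceil$. Replace each vertex $v$ by a zero-cost path $v_1u_1v_2\cdots u_{t-1}v_t$, where $t=\lceil\deg(v)/D\rceil$. Give each copy $v_i$ at most $D$ of the original edges. A perfect matching uses exactly one copy for an original edge, and any copy can play this role. The new instance is therefore equivalent, with $O(N)$ vertices and $\tau\le D+2$. A heap implements (C), and single-edge bicliques with $\tilde s=s_y$ implement (T).

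### Hungarian search

Let $y$ be feasible and let $M$ be any matching, whose edges may have positive slack. A *search* grows an alternating tree from a free vertex, its root. Tree vertices of the root's color are *outer*, and the others are *inner*. It repeats these steps:

1. Find a minimum-slack edge $uv$ with $u$ outer and $v$ outside the tree. One exists by Hall's condition.
2. Raise $y$ by this slack on the outer vertices, and lower it by the same amount on the inner vertices.
3. If $v$ is free, augment and stop. Otherwise add $v$ and its mate to the tree.

The potential stays feasible and changes only on the tree. Matched edges keep their slacks, and edges entering the matching have slack $0$.

We use two copies of (C), one for each root color, and a common offset for the outer vertices. After $O^*(n)$ setup, each search in a sequence costs $O^*(\text{size of its tree})$. In particular, an instance can be solved in $O^*(n^2)$ time. Oracle (C) also lets us extend a feasible potential to new vertices one at a time, by giving each a low enough value.

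**Lemma 5 (bottleneck).** Given a feasible $y$ and $t\le n$, we can find in $O^*(N)$ time a matching with $t$ edges whose largest slack is at most $\alpha$ times the least possible.

*Proof.* It suffices to find the least $\theta$ for which $\{\tilde s\le\theta\}$ has a matching with $t$ edges. Testing one value is a maximum flow computation in a hub network.

Use binary search with random pivots, which takes $O(\log N)$ tests in expectation. We must sample a uniform edge with $\theta_1<\tilde s<\theta_2$. Compute the red degrees in $\{\tilde s<\theta_2\}$ and in $\{\tilde s\le\theta_1\}$. Choose a red vertex in proportion to the difference, list its edges in this range, and choose one uniformly. ∎

## 3. The threshold oracle for geometric costs

We use the standard range-tree decomposition.

**Lemma 6.** Let $f_1,\dots,f_d$ be real functions on $A'$, and $g_1,\dots,g_d$ real functions on $B'$, with $d$ constant. Then $A'\times B'$ can be partitioned into bicliques on which every $f_i(a)-g_i(b)$ has constant sign in $\{-,0,+\}$. The total size and time are $(|A'|+|B'|)\,\mathrm{polylog}\,N$.

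*Proof.* For $d=1$, split both sets into the values below, equal to and above their joint median. Only the below–below and above–above products need recursion. For larger $d$, apply this repeatedly inside each biclique. ∎

For $\ell_1$, take $\tilde s=s_y$. The condition $s_y(ab)\le\theta$ says that $\langle\sigma,a\rangle-y(a)\le\langle\sigma,b\rangle+y(b)+\theta$ for all sign vectors $\sigma$. The strict version is similar, so Lemma 6 gives (T).

For the planar costs, call a function on a biclique *simple* if it is the maximum of $O(1)$ nonnegative terms, each of one of two forms:

- $f(a)g(b)$, with $f,g\ge0$;
- $q_b(\omega_a)$, where $\omega_a$ is a unit vector and $q_b$ is an affine function on $\mathbb R^2$.

Whether such a term is at most $\theta$, or below $\theta$, is decided by $O(1)$ comparisons between a function of $a$ and a function of $b$. For the first form, compare $f(a)$ with $\theta/g(b)$, treating $g(b)=0$ separately. For the second, the admissible directions form an arc, so compare the position of $\omega_a$ on the circle with the arc's endpoints.

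By Lemma 6, oracle (T) therefore follows from the next lemma.

**Lemma 7.** Let $c$ be the planar Euclidean or squared Euclidean cost, and let $y$ be feasible. In time $N^{1+o(1)}$ we can partition $A\times B$ into bicliques of total size $N^{1+o(1)}$, each with a simple function within a constant factor of $s_y$.

*Proof.* Put $F_b(x)=c(x,b)-y(b)$ for $x\in\mathbb R^2$, and let $g=2^{\lceil\sqrt{\log_2N}\rceil}$.

**The recursion.** Consider a product $A'\times B'$. If $|B'|\le g$, output the bicliques $A'\times\{b\}$. On each of them the slack is a function of $a$ alone.

Otherwise sample $g$ points of $B'$. Divide the minimization diagram of their functions $F_b$ into $O(g)$ cells of constant description complexity, as specified below. Each cell $\sigma$ has an *owner* $b_0$, whose function is smallest among the sample throughout $\sigma$. Assign each red point to one cell containing it.

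Call $b\in B'$ *safe* for $\sigma$ if $h_b:=F_b-F_{b_0}$ is nonnegative throughout $\sigma$. For $a\in\sigma$ and safe $b$,
$$s_y(ab)=s_y(ab_0)+h_b(a), \tag{2}$$
and both summands are nonnegative. For each cell, output the biclique between its red points and its safe blue points. Recurse on its red points and its unsafe blue points.

The sets of unsafe weighted points are semialgebraic ranges of constant complexity, so they have bounded VC dimension. No sampled point is unsafe. By the $\varepsilon$-net theorem [HW87], with probability at least $1/2$ every cell has $O(|B'|\log g/g)$ unsafe points. Resample until this holds.

The depth is $O(\sqrt{\log N})$. From one level to the next, the number of red occurrences does not grow, and the number of blue occurrences grows by a factor $O(\log g)$. A node takes $(|A'|+|B'|)g^{O(1)}$ time by brute force. So the whole recursion has time and output size $(|A'|+|B'|)N^{o(1)}$.

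It remains to specify the cells, test safety in constant time, and approximate (2).

**Squared cost.** Each $h_b$ is affine, and the diagram is a power diagram, of complexity $O(g)$. Clip it to a triangle containing all the points, and triangulate it. A point $b$ is safe for a triangle exactly when $h_b\ge0$ at its corners $v_1,v_2,v_3$. In barycentric coordinates,
$$h_b(a)=\sum_{i=1}^3\lambda_i(a)h_b(v_i).$$
So (2) is a sum of four nonnegative products, and their maximum is the required simple function.

**Euclidean cost.** We make a preliminary partition before running the recursion. Apply Lemma 6 to the two coordinates. In each resulting biclique, the two colors lie in opposite closed quadrants at some point $o$. Apply Lemma 6 again to compare $|a-o|$ with $|b-o|$.

Exchanging colors if necessary, we may assume $|b-o|\le|a-o|$ throughout the biclique. For its points $a,b,b_0$, the quadrant condition gives
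$$|a-o|\le|a-b|\le2|a-o|,\qquad |b-b_0|\le\sqrt2\,|a-o|. \tag{3}$$
Run the recursion on each such biclique.

Translate an owner $b_0$ to the origin. Write $x=\rho\omega$ with $|\omega|=1$, and put $\kappa_b=y(b)-y(b_0)$. Then $h_b(x)=|x-b|-\rho-\kappa_b$. For every real $\kappa$,
$$(|x-b|-\rho-\kappa)(|x-b|+\rho+\kappa)=|b|^2-\kappa^2-2\rho(\langle\omega,b\rangle+\kappa). \tag{4}$$

Discard a sampled point whenever another remaining sampled point has a function that is nowhere larger. Any two remaining points $b,b_0$ then satisfy $|\kappa_b|<|b|$. By (4), for $\rho>0$ we have $h_b(x)\ge0$ exactly when
$$1/\rho\ \ge\ w_b(\omega):=\frac{2(\langle\omega,b\rangle+\kappa_b)}{|b|^2-\kappa_b^2}.$$

Cut the region of $b_0$ along the rays where the largest of $0$ and the functions $w_b$ changes. An additively weighted Voronoi diagram has linear complexity [Sha85], so there are $O(g)$ cells in total. Each has the form
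$$\sigma=\{0\}\cup\{\rho\omega:\ \omega\in J,\ \rho>0,\ 1/\rho\ge w(\omega)\},$$
where $J$ is a closed arc and $w$ is affine and nonnegative on $J$.

Now take any $b\in B'$. Safety at the origin requires $\kappa_b\le|b|$. Assume this, and define
$$\kappa=\max(\kappa_b,-|b|),\qquad \mu_b=|b|^2-\kappa^2\ge0,\qquad q_b(\omega)=\mu_bw(\omega)-2(\langle\omega,b\rangle+\kappa).$$
The right side of (4) equals $\rho\,[\mu_b(1/\rho-w(\omega))+q_b(\omega)]$.

We claim that $b$ is safe exactly when $q_b\ge0$ on $J$, which can be tested in constant time.

- Suppose $b$ is safe. The first factor in (4) is nonnegative on $\sigma$: by safety if $\kappa=\kappa_b$, and by the triangle inequality otherwise. The second factor is at least $|b|+\kappa\ge0$. Letting $1/\rho$ decrease to $w(\omega)$ gives $q_b(\omega)\ge0$.
- Suppose $q_b\ge0$ on $J$. Then (4) gives $|x-b|\ge|\rho+\kappa|\ge\rho+\kappa_b$ on $\sigma$, so $b$ is safe.

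Put red points located at the origin in a separate biclique, where $h_b(a)$ depends only on $b$. For any other $a=\rho\omega\in\sigma$ and safe $b$, equations (2) and (4) give
$$s_y(ab)=s_y(ab_0)+(\kappa-\kappa_b)+\frac{\rho}{|a-b|+\rho+\kappa}\Big[\mu_b\big(1/\rho-w(\omega)\big)+q_b(\omega)\Big].$$
By (3) and $|\kappa|\le|b-b_0|$, the fraction lies in $[1/6,4]$. Dropping it leaves four nonnegative terms of the permitted forms. Their maximum is the required simple function. ∎

## 4. One scale

**Lemma 8.** Given a solution of gap $\Gamma>0$, we can find one of gap at most $\Gamma/2$ in $O^*(N)$ time.

*Proof.* Let $(M,y)$ be the solution. Put $\eta=\Gamma/(4\alpha n)$, and let $C$ be the least power of two with $C\eta>\Gamma$. Apply (T) to $y$.

For an edge $e$, let $\hat c(e)$ be the largest $x\in\{0,1,2,4,\dots,C\}$ with $x\eta\le\tilde s(e)$. Give non-edges the value $C$. Then $\eta\hat c\le s_y$ on edges, and $s_y\le\alpha\eta(2\hat c+1)$ wherever $\hat c<C$.

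For each $x<C$ in this list, with successor $x^+$, take the hub network of $\{\tilde s<x^+\eta\}$ and charge $x$ for passing through a hub. Add one hub of cost $C$ for all of $A\times B$. The cheapest route from $a$ to $b$ now costs $\hat c(ab)$.

Give each arc capacity $n+1$, each red vertex supply $1$, and each blue vertex demand $1$. A min-cost flow yields a perfect matching $M'$ minimizing $\hat c$. Compute distances $\pi$ in the residual network from an added source joined to all nodes. Put $p=-\pi$ on $A$ and $p=\pi$ on $B$. No arc is saturated, so
$$p(a)+p(b)\le\hat c(ab)\ \text{ for all } a,b,\qquad p(V)=\hat c(M').$$

Since $\eta\hat c(M')\le\eta\hat c(M)\le\Gamma$, the matching $M'$ uses no pair of cost $C$. There are two cases.

- If $\eta\hat c(M')\le\Gamma/(8\alpha)$, then $s_y(M')\le\Gamma/4+\alpha\eta n=\Gamma/2$. Return $(M',y)$.
- Otherwise replace $y$ by $y+\eta p$. This potential is feasible, and the gap of $(M,y)$ falls by more than $\Gamma/(8\alpha)$. Repeat with the same $\Gamma$ and $\eta$.

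After $4\alpha$ occurrences of the second case, $(M,y)$ has gap at most $\Gamma/2$. ∎

*Proof of Theorem 2.* The potential $y=0$ is feasible, and Lemma 5 gives a solution of gap at most $\alpha N\cdot\mathrm{OPT}$. Apply Lemma 8 at most $\lceil\log_2(\alpha N/\varepsilon)\rceil$ times. In the integer case, all costs are integers and $\mathrm{OPT}\le2N\Delta^2$. So $\varepsilon=1/(4N\Delta^2)$ gives an exact optimum. ∎

## 5. Repairing a potential with few errors

The next lemma tolerates arbitrarily large errors at $k$ unknown vertices.

**Lemma 9.** There are a number $K=2^{O(\log^{3/2}N)}$, with $K\ge1$, and an algorithm with the following properties. Given $\hat y\in\mathbb R^V$ and a positive integer $k<n/3$, it runs in time $O^*(N+k^2)$ and returns a solution or reports failure.

Suppose some optimal potential $y^*$ and some $\zeta\ge0$ satisfy $|\hat y-y^*|\le\zeta$ at all but at most $k$ vertices. Then with probability at least $3/4$ it returns a solution of gap at most $K\zeta$. The algorithm is not given $y^*$ or $\zeta$.

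*Proof.* Let $M^*$ be an optimal matching. Put
$$R=2^{\lceil\sqrt{\log_2N}\rceil},\qquad t=\lceil\sqrt{\log_2N}\rceil+1,\qquad L=8t.$$
Start from $h_0=k_0=3k$ and $\zeta_0=6\alpha\zeta$, and define
$$h_{i+1}=\lfloor h_i/R\rfloor,\qquad k_{i+1}=7L^2Rk_i,\qquad \zeta_{i+1}=\alpha(N+2)\zeta_i.$$

Before round $i$, we hold a feasible $y$ and a matching $M$ with $n-h_i$ edges. The intended invariant is:

> $(I_i)$ Every edge of $M$ has slack at most $\zeta_i$, and $|y-y^*|\le\zeta_i$ outside a set $Z_i$ of at most $k_i$ vertices.

We stop when $h_i=0$, which takes at most $t$ rounds. The invariant then gives the lemma with $K=6\alpha N(\alpha(N+2))^t$.

**Initialization.** Repeat $k$ times, or until no edge remains: remove both ends of a remaining edge of least $\hat y$-slack. Every remaining edge then has slack at least $-2\zeta$. Otherwise there would be $k+1$ disjoint edges of slack below $-2\zeta$, each containing an exceptional vertex.

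Lower all remaining red potentials by the least nonnegative amount that makes the remaining edges feasible. This amount is at most $2\zeta$. Extend the potential feasibly to the removed vertices, and call the result $y$.

Now $|y-y^*|\le3\zeta$ outside at most $3k$ vertices. So at least $n-3k$ edges of $M^*$ have slack at most $6\zeta$. Lemma 5 supplies a matching satisfying $(I_0)$.

**Round $i$.** Put $q=h_i/(LRk_i)\le1$. At the start of the round, only the $2h_i$ free vertices are marked *touched*. Run a Hungarian search from each of them that is still free when its turn comes, with the following change.

Suppose step 3 of a search reaches an untouched vertex $v$, with mate $v'$. Mark both as touched, and toss a coin with heads probability $q$.

- On tails, continue normally.
- On heads, flip the alternating path from the root through $v$ to $v'$, and end the search. The root is now matched and $v'$ is free. Call $v'$ *parked*.

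We never search from a parked vertex, although another search may end there and match it. If the round needs more than $2L^2Rk_i$ tosses, report failure. Otherwise, after the searches, use Lemma 5 to choose a new matching with $n-h_{i+1}$ edges.

**Analysis of a round.** Assume $(I_i)$. Flips and potential changes involve only touched vertices. So untouched vertices remain matched in their original pairs, and each pair causes at most one toss. After the searches, every free vertex is parked and has the same potential as at the start of the round. All matched edges still have slack at most $\zeta_i$.

There are at most $2h_i$ heads, so the expected number of tosses is at most $2h_i/q=2LRk_i$. By Markov's inequality, the round reports failure with probability at most $1/L$. Otherwise at most $2h_i+4L^2Rk_i$ vertices are touched. Adding them to $Z_i$ gives a valid set $Z_{i+1}$ of size at most $k_{i+1}$.

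At most $k_i$ tosses concern a pair that meets $Z_i$. So the expected number of parked vertices in $Z_i$ is at most $qk_i=h_i/(LR)$. Except with probability $1/L$, there are at most $h_{i+1}$ of them.

Suppose both good events occur, and let $M$ be the matching after the searches. Its free vertices are paired by disjoint augmenting paths in $M\triangle M^*$. All but at most $h_{i+1}$ of these paths have both ends $a,b$ outside $Z_i$. For such a path $P$, the potentials of internal vertices cancel, so
$$s_y(P\cap M^*)-s_y(P\cap M)=-s_{y^*}(P\cap M)+(y^*-y)(a)+(y^*-y)(b)\le2\zeta_i.$$
Hence every edge of $P\cap M^*$ has slack at most $(N+2)\zeta_i$.

Augmenting along all these paths would give a matching with at least $n-h_{i+1}$ edges, each of slack at most $(N+2)\zeta_i$. So the matching returned by Lemma 5 satisfies $(I_{i+1})$. Over all rounds, the probability of a bad event is at most $2t/L=1/4$.

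**Time.** Whether or not the hypothesis holds, round $i$ makes at most $2h_i$ searches, each on at most $k_{i+1}$ vertices. Moreover,
$$h_ik_{i+1}\le9k^2R(7L^2)^t=k^2N^{o(1)}.$$
All other work takes $O^*(N)$ time. ∎

## 6. A random tree

Put $z=1/(32N^2)$. For a subgraph $G$ of an instance, define
$$W_G(u,v)=\sum_{\text{walks }P\text{ from }u\text{ to }v\text{ in }G}z^{|P|}.$$
Here $|P|$ counts edges, and the empty walk is included when $u=v$. Degrees are at most $N$, so $W_G(u,v)\le1/(1-zN)\le2$.

**Lemma 10.** Given a connected compact graph $G$ and a root $r$, we can sample in $O^*(N)$ time a spanning tree with the following property. For every vertex $v$ and every walk $P$ from $r$ to $v$,
$$\Pr[\text{the tree path to } v \text{ is } P]\le \frac{2z^{|P|}}{W_G(r,v)}.$$

*Proof.* We approximate $W_G(r,\cdot)$ in order of decreasing magnitude, in the spirit of entrywise linear solvers [FGY25]. Settle $r$ in phase $0$, with $X(r)=1$. In phase $i\ge1$, an unsettled vertex $v$ has the tentative value
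$$T_i(v)=z\sum_{\substack{u\sim v\\ u\text{ settled before phase }i}}X(u).$$
If $T_i(v)\ge2^{-i}$, settle $v$ with $X(v)=T_i(v)$. Independently choose its parent $u$ among the vertices in the sum, with probability $zX(u)/X(v)$.

The probability of any possible tree path $P$ telescopes to $z^{|P|}/X(v)$. So it suffices to prove $W_G(r,v)\le2X(v)$.

A vertex settled in phase $i$ satisfies $2^{-i}\le X(v)\le2^{2-i}$. The upper bound follows by induction: $v$ was not settled in phase $i-1$, so $X(v)\le2^{1-i}+zN2^{3-i}\le2^{2-i}$. Consequently, with $\beta=4zN=1/(8N)$,
$$z\sum_{\substack{u\sim v\\ u\text{ settled in phase }i\text{ or later}}}X(u)\le\beta X(v).$$

Number the vertices $\nu(v)=1,2,\dots$ in order of phase, and put $X'(v)=(1+2\beta)^{\nu(v)}X(v)$. There are at most $2N$ vertices, so $X'\le2X$. Separating the neighbors settled in earlier phases from the others gives
$$\mathbf 1_{v=r}+z\sum_{u\sim v}X'(u)\le(1+2\beta)^{\nu(v)-1}X(v)+2\beta X(v)\le X'(v).$$
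Iterating this inequality bounds every partial sum of the series $W_G(r,v)$ by $X'(v)$. Hence $W_G(r,v)\le2X(v)$.

For the running time, note that every neighbor of a vertex settled in phase $i$ is settled by phase $i+\lceil\log_2(1/z)\rceil$. Any two vertices of a biclique are within distance two. So a biclique has both settled and unsettled vertices during only $O(\log N)$ phases. In each phase, scan only those bicliques. Prefix sums of $X$ on their two sides give the tentative values and allow parents to be sampled by binary search. ∎

## 7. Splitting an instance

Set
$$\varphi=N^{-1/4},\qquad r_0=\lceil2\varphi^{-1}\ln N\rceil+1,\qquad \ell=8r_0+1.$$
Then $\varphi\le1/2$ and $(1+\varphi)^{r_0}>N$.

**Lemma 11.** Suppose we are given an optimal solution and a feasible $y$ with $\mathrm{OPT}-y(V)\le\gamma$. In $O^*(n)$ time we can find an optimal potential $y^\circ$ with $y^\circ\le y$ on $A$ and $y^\circ\le y+\gamma$ on $B$.

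*Proof.* Write the optimal solution as $(M^*,y^*)$, with $M^*=\{a_ib_i\}$. For each edge $a_ib_j$, form an arc $i\to j$ of length $s_{y^*}(a_ib_j)\ge0$. Dijkstra's algorithm with oracle (C) computes
$$d_i=\min_j\big(\mathrm{dist}(i,j)+y(a_j)-y^*(a_j)\big).$$
Put $y^\circ(a_i)=y^*(a_i)+d_i$ and $y^\circ(b_i)=y^*(b_i)-d_i$. This potential is feasible, has zero slack on $M^*$, and is at most $y$ on $A$.

Let $\delta=y^\circ-y$, and take a simple path $i=i_0,\dots,i_t$ attaining $d_i$. Then $\delta(a_{i_t})=0$. Each edge $a_{i_p}b_{i_{p+1}}$ has zero $y^\circ$-slack, so $\delta(a_{i_p})+\delta(b_{i_{p+1}})\ge0$. Also $\delta(a_{i_p})+\delta(b_{i_p})=s_y(a_{i_p}b_{i_p})$. Summing along the path gives $\delta(b_i)\le s_y(M^*)\le\gamma$. ∎

**Lemma 12.** Let $(M,y)$ have gap $\gamma>0$. In $O^*(N)$ time we can delete some number $d$ of matched pairs and partition the others into *parts*. Each part $P$, viewed as an induced instance, receives a compact spanning subgraph $G_P$. The following hold.

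(a) $G_P$ has diameter at most $\ell$ and contains every edge of $P$ with $s_y\le2\gamma$.

(b) Every edge of $G_P$ lies in a perfect matching of the whole instance of cost at most $\mathrm{OPT}+\alpha N(N+1)\gamma$.

(c) $d\le4\varphi S$, where $S$ is the total size of the parts of size at most $n/2$.

(d) Optimal solutions of the parts can be combined into an optimal solution of the whole instance in $O^*((d+1)N)$ time.

*Proof.* Let $H=\{\tilde s\le(N+1)\gamma\}$, which contains $M$. Direct its edges from red to blue, and add a reverse arc for each edge of $M$. Compute the strongly connected components using the hub network.

Let $H'$ consist of the edges of $H$ inside components. Splitting each biclique by component keeps it compact. Every edge of $H'$ is in $M$ or on an alternating cycle, so it lies in a perfect matching of $H$. That matching has total slack at most $\alpha N(N+1)\gamma$. By (1), property (b) holds for every edge of $H'$.

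**Forming the parts.** View $H'$ as undirected, with each matched pair contracted to one node. Let $U$ be the set of unprocessed nodes. Choose a center in $U$, and let $B_r$ be its ball of radius $r$ within $U$.

1. Starting at $r=0$, increase $r$ while $|B_r|\le n/2$ and $|B_{r+1}|>(1+\varphi)|B_r|$.
2. If now $|B_r|>n/2$, keep increasing $r$ while $|B_{r+1}\setminus B_r|>\varphi|U\setminus B_{r+1}|$.
3. Make $B_r$ a part, delete $B_{r+1}\setminus B_r$, and remove both sets from $U$.

Repeat until $U$ is empty, and let $G_P=H'[P]$. Once a side of a biclique has been scanned, all its remaining vertices leave $U$ with the current ball. So each side is scanned once, and the total time is $O^*(N)$.

Each increase in step 1 multiplies $|B_r|$ by more than $1+\varphi$. Each increase in step 2 divides $|U\setminus B_r|$ by more than $1+\varphi$. Hence $r\le2r_0$. After undoing the contractions, the diameter is at most $8r_0+1$. Each part lies in one strong component, so $G_P=H[P]$. This proves (a).

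Step 2 applies at most once. The nodes that remain after it end up in small parts or are deleted. Therefore $d\le\varphi S+\varphi(S+d)$, which gives (c).

**Combining solutions.** Number the strong components $1,2,\dots$ so that arcs between them go from lower to higher numbers. In component $j$, add $j\gamma$ to the red potentials and subtract $j\gamma$ from the blue ones. Call the result $y'$. Slacks inside parts are unchanged.

Every edge between different parts has $y'$-slack at least $\gamma$:

- If it is in $H$, it goes to a higher component, because no edge of $H'$ joins two parts. So it gains at least $\gamma$.
- Otherwise its slack exceeded $(N+1)\gamma$, and it loses at most $N\gamma$.

Apply Lemma 11 to $y'$ in each part. Each slack between parts falls by at most $\gamma$, so the resulting potentials are jointly feasible. The optimal matchings of the parts have zero slack. Extend the potential to the deleted vertices and run $d$ Hungarian searches. The result has gap $0$, which proves (d). ∎

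## 8. The exact algorithm

Put $k=\lceil\sqrt N\rceil$. A recursive call receives an instance, a solution $(M,y)$ of gap $\Gamma$, and a compact spanning subgraph $G$ such that
$$G\text{ has diameter at most }\ell\text{ and contains every edge with }s_y\le2\Gamma. \tag{5}$$

1. **Base case.** If $n\le3k$, solve the instance by Hungarian searches and return.
2. **Jump.** Choose a root $r\in V$ uniformly, and sample a tree of $G$ by Lemma 10. Define $\hat y$ by $\hat y(r)=0$ and $\hat y(u)+\hat y(v)=c(uv)$ on tree edges. Run Lemma 9 on $\hat y$ and $k$. Keep its output if it is a solution of gap less than $\Gamma$, and otherwise keep $(M,y)$. Let $\Gamma_1\le\Gamma$ be the gap of the solution kept.
3. **Refine.** Apply Lemma 8 until the gap $\gamma$ satisfies
$$\gamma\le\frac{\Gamma_1}{4\alpha KN^2(N+1)}.$$
If $\gamma=0$, return the solution.
4. **Split.** Apply Lemma 12. Recurse on each part $P$, with the restricted solution and the graph $G_P$. Combine the results.

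The initial call starts from any feasible potential and a perfect matching from Lemma 5. It skips step 2, takes $\Gamma_1=\Gamma$, and needs no graph $G$.

Lemma 12(a) gives (5) for all other calls. By Lemma 12(d), every returned solution is optimal. It remains to bound the time.

### Progress of one call

A call is *proper* if it executes step 2. For a graph $G$ of diameter at most $\ell$, define
$$\Phi(G)=\sum_{u,v\in V}\left(1+\ln\frac{W_G(u,v)}{z^\ell}\right).$$
Since $z^\ell\le W_G(u,v)\le2$, each summand lies between $1$ and $O(\ell\log N)$. The *drop* of a proper call is $\Phi(G)-\sum_P\Phi(G_P)$, where the sum is over its children.

**Lemma 13.** The drop of a proper call is always nonnegative. Conditioned on everything before the call, it is at least $|V|k/8$ with probability at least $1/2$.

*Proof.* Fix an optimal potential $y^*$ of the call's instance before any of the call's random choices. Write $s^*=s_{y^*}$.

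Let $e$ be an edge of a child's graph. By Lemma 12(b) and step 3, $e$ lies in a perfect matching of cost at most $\mathrm{OPT}+\Gamma_1/(4KN)$. Applying (1) to $y^*$ and to the incoming potential $y$ gives
$$s^*(e)\le\frac{\Gamma_1}{4KN},\qquad s_y(e)\le\Gamma+\frac{\Gamma_1}{4KN}\le2\Gamma. \tag{6}$$
By (5), every $G_P$ is a subgraph of $G$. The children are vertex-disjoint, so the drop is nonnegative.

For $t\ge0$, let $G_t$ be the spanning subgraph of $G$ formed by its edges with $s^*\le t$. Put
$$\Lambda(t)=\sum_{u,v\in V}\left(1-\frac{W_{G_t}(u,v)}{W_G(u,v)}\right).$$
This is a nonincreasing, right-continuous step function that is eventually zero. Let $\theta$ be the least $t\ge0$ with $\Lambda(t)\le|V|k/8$. The algorithm does not know $\theta$.

Call a vertex *bad* if its tree path uses an edge outside $G_\theta$. For a given root $r$, summing Lemma 10 over such walks gives
$$\Pr[v\text{ is bad}]\le2\left(1-\frac{W_{G_\theta}(r,v)}{W_G(r,v)}\right).$$
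The root is uniform, so the expected number of bad vertices is at most $2\Lambda(\theta)/|V|\le k/4$. With probability at least $3/4$ there are at most $k$.

Shift $y^*$ so that $y^*(r)=0$, which leaves $s^*$ unchanged. On a tree edge,
$$(\hat y-y^*)(u)+(\hat y-y^*)(v)=s^*(uv).$$
So $|\hat y-y^*|\le2N\theta$ at every vertex that is not bad. By Lemma 9, with probability at least $(3/4)^2>1/2$,
$$\Gamma_1\le2KN\theta. \tag{7}$$

Assume (7). If the call has no children, its drop is $\Phi(G)\ge|V|^2\ge|V|k/8$.

Otherwise $\Gamma_1>0$, so $\theta>0$. By (6) and (7), every $G_P$ is a subgraph of $G_{\theta/2}$. A pair $u,v$ that does not lie in a common child contributes at least $1$ to the drop. A pair in a common child $P$ contributes
$$\ln\frac{W_G(u,v)}{W_{G_P}(u,v)}\ \ge\ 1-\frac{W_{G_P}(u,v)}{W_G(u,v)}\ \ge\ 1-\frac{W_{G_{\theta/2}}(u,v)}{W_G(u,v)}.$$
So the drop is at least $\Lambda(\theta/2)$. This exceeds $|V|k/8$ by the minimality of $\theta$. ∎

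### Proof of Theorem 4

Say that a proper call is *successful* if its drop is at least $|V|k/8$. Fix a power of two $x$, and consider the proper calls with size in $(x/2,x]$.

Sizes never increase down the recursion, and siblings are disjoint. So the topmost calls in this class are vertex-disjoint, and there are at most $2N/x$ of them. Each has $\Phi=O(x^2\ell\log N)$.

Drops are nonnegative and telescope, so the total drop in the class is $O(Nx\ell\log N)$. A successful call in the class has drop at least $xk/8$. Summing over the $O(\log N)$ classes, the number of successful calls is always
$$O\!\left(\frac{N\ell\log^2N}{k}\right)=O(N^{3/4}\log^3N).$$
By Lemma 13, the expected number of proper calls is at most twice this bound.

The running time has three parts.

- **Jumping, refining and splitting.** Step 2 takes $O^*(N+k^2)=O^*(N)$ time. Step 3 uses $O(\log(KN))=N^{o(1)}$ applications of Lemma 8. Apart from recursion and reinsertion of deleted pairs, step 4 takes $O^*(N)$ time. The total over the initial call and all proper calls is $O^*(N^{7/4})$.
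- **Reinsertion.** A red vertex enters a part of at most half its parent's size at most $\log_2N$ times. By Lemma 12(c), at most $4\varphi N\log_2N=O(N^{3/4}\log N)$ pairs are deleted in total. Each costs $O^*(N)$ to reinsert.
- **Base cases.** These are vertex-disjoint and have size at most $3k$. Together they cost $O^*(Nk)=O^*(N^{3/2})$.

The total expected time is $O^*(N^{7/4})$. This proves Theorem 4, and with it Theorems 1 and 3. ∎
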